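\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\CC}{\mathbb C}\newcommand{\PP}{\mathbb P}\newcommand{\QQ}{\mathbb Q}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\OO}{\mathcal O}\newcommand{\D}{\mathcal D}
\newcommand{\ff}{\mathfrak f}\newcommand{\ft}{\mathfrak t}\newcommand{\ep}{\varepsilon}
\newcommand{\bb}{\beta_\bullet}\newcommand{\vir}{\mathrm{vir}}\newcommand{\GW}{\mathrm{GW}}
\newcommand{\sE}{\mathsf E}\newcommand{\sB}{\mathsf B}\newcommand{\sP}{\mathsf P}
\DeclareMathOperator*{\Res}{Res}\DeclareMathOperator{\add}{add}\DeclareMathOperator{\dv}{div}

\newtheorem{result}{Theorem}\renewcommand{\theresult}{\Alph{result}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{problem}{Problem}
\newtheorem{remark}[theorem]{Remark}

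\title[The G\"ottsche--Yau--Zaslow formula for any number of nodes]{The G\"ottsche--Yau--Zaslow formula for any number of nodes and the spectral curves of Hill's equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The G\"ottsche--Yau--Zaslow formula counts $\delta$-nodal curves on a surface by means of quasimodular forms, provided $\delta$ is so small that non-reduced curves do not interfere. We prove a formula that holds for every $\delta$. It expresses all Severi degrees of $\PP^2$, and more generally the Gromov--Witten counts of curves through points on any surface with $p_g=q=0$, as finite sums of residues. The elliptic curve in G\"ottsche's formula is replaced by the spectral curves of Hill's equation, and the form $DG_2$ by the action variables of the KdV equation. We deduce this from an explicit identity, valid on every smooth projective surface, between virtual classes of stable maps and Seiberg--Witten classes. As an application, we find the class of the $\delta$-nodal locus in a $\PP^2$-bundle for all degrees and all $\delta$, and we prove the threshold expected by Laarakker for planar curves in $\PP^3$.
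\end{abstract}

\maketitle

\section{Introduction}

\subsection{The G\"ottsche threshold}
We work over $\CC$, and (co)homology has rational coefficients unless stated otherwise. Let $S$ be a smooth projective surface with canonical class $K$. For $\beta\in H^2(S,\ZZ)$, let $S_\beta$ be the Hilbert scheme of effective divisors of class $\beta$, and put $v(\beta)=\beta(\beta-K)/2$. Let $M_g(S,\beta)$ be the space of stable maps from possibly disconnected curves with $\chi(\OO)=1-g$ that contract no connected component. Let $N(\beta,n)$ be its Gromov--Witten invariant with $n$ point insertions, so that $g-1=n+K\beta$. For $S=\PP^2$ this is the \emph{Severi degree} $N^{d,\delta}$, the number of curves of degree $d$ with $\delta=v(\beta)-n$ nodes through $n$ general points.

\begin{problem}
Give a universal formula for $N(\beta,n)$, valid for all $\beta$ and $n$.
\end{problem}

A stable map has an image divisor, which gives a morphism $\dv\colon M_g(S,\beta)\to S_\beta$.

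\begin{problem}
Determine the class $\GW(\beta)=\sum_g\dv_*[M_g(S,\beta)]^\vir\in H_*(S_\beta)$.
\end{problem}

When $\beta$ is sufficiently ample compared with $\delta$, the first problem is solved by the formula conjectured by G\"ottsche \cite{Go} and proved by Tzeng \cite{Tz}; see also \cite{KST} and the survey \cite{BD}. For $p_g=q=0$ it reads
\begin{equation}\label{GYZ}
N(\beta,n)=\Res_{w=0}\ w^n\,W B_0^{K^2}\,q^{-v(\beta)}B_1^{K\beta}\,\frac{dw}{w}\,,
\end{equation}
with $w=DG_2(q)=\sum_k k\sigma_1(k)q^k$ and $W=w/\sqrt{\Delta\, D^2G_2}$. Here $D=q\,d/dq$, and $B_0,B_1$ are the series that G\"ottsche calls $B_1,B_2$. Kleiman and Piene \cite{KP} and Laarakker \cite{La} treat families of surfaces, again under hypotheses that keep non-reduced curves away.

Such a hypothesis is necessary. On $\PP^2$, formula \eqref{GYZ} holds for $\delta\le 2d-2$ \cite{KS}, and it fails at $\delta=2d-1$, the codimension of the locus of non-reduced curves. Since $\delta$ ranges up to $\binom d2$, most Severi degrees lie beyond this \emph{G\"ottsche threshold}. They can be computed recursively \cite{CH}, tropically \cite{Mi} or in a Fock space \cite{CP}, but to our knowledge no formula of the type \eqref{GYZ} has been given for them. We will show that \eqref{GYZ} is the first term of an exact formula.

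\subsection{Hill curves}
Consider a real hyperelliptic curve
\[\Sigma\colon\quad \eta^2=P(\lambda)=(\lambda-e_0)\cdots(\lambda-e_{2r})\,,\qquad e_0<\dots<e_{2r}\,.\]
Let $\mathsf a_j$ be the cycle over the gap $[e_{2j-1},e_{2j}]$. There is a unique monic polynomial $Q$ of degree $r$ such that $dp=Q(\lambda)\,d\lambda/2\eta$ has vanishing $\mathsf a$-periods. We call $\Sigma$ a \emph{Hill curve} if the integral of $dp$ over each band $[e_{2j-2},e_{2j-1}]$ is $\pm\frac12$. These are the spectral curves of the $2\pi$-periodic Schr\"odinger operators whose open gaps are the first $r$ ones. The numbers
\[w_j=\frac1{4\pi}\Big|\oint_{\mathsf a_j}\lambda\,dp\Big|\]
are, up to normalization, the action variables of the KdV equation. They determine $\Sigma$ up to a translation of $\lambda$ \cite{MO,KaP}.

Let $\tau$ be the period matrix of $\Sigma$, and let $\mathsf A=(\oint_{\mathsf a_j}\lambda^{k-1}d\lambda/\eta)_{j,k\le r}$. Put
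\begin{equation}\label{qW}
q_{ij}=e^{-2\pi\operatorname{Im}\tau_{ij}}\,,\qquad
W=\frac{\mathrm{const}\cdot w_1\cdots w_r}{\big|\det(\mathsf A)^{12}\operatorname{Disc}(P)\prod_iQ(e_i)\big|^{1/2}}\,.
\end{equation}
We will see that, with the constant chosen so that $W(0)=1$, these are power series in $w_1,\dots,w_r$ with rational coefficients, compatible with setting $w_r=0$. Their leading terms are
\[q_{jj}=\frac{w_j}{j^3}(1+\cdots)\,,\qquad q_{ij}=\Big(\frac{j-i}{j+i}\Big)^2+\cdots\quad(i\ne j)\,.\]
For a finitely supported sequence of integers $m=(m_1,m_2,\dots)$, write $|m|=\sum jm_j$. We define invertible series $B_0,B_1,B_2,\dots$ in the $w_j$ by the theta function identity
\begin{equation}\label{theta}
\sum_m x^{|m|}\prod_j q_{jj}^{m_j(m_j-1)/2}B_j^{-m_j}\prod_{i<j}q_{ij}^{m_im_j}=B_0\,e^x\big(1+O(x^{-1})\big)\,.
\end{equation}
Here and below, $O(x^{-1})$ stands for an expression containing only negative powers of $x$.

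\subsection{Results}
A \emph{decomposition} $\bb$ of $\beta$ is a sequence of effective classes, possibly zero, with $\beta=\beta_1+2\beta_2+3\beta_3+\cdots$. There are finitely many.

\begin{result}\label{A}
Equation \eqref{theta} has a unique solution. Let $S$ be a surface with $p_g=q=0$, for example a rational surface. Then for all $\beta$ and all $n\ge0$ we have
\[N(\beta,n)=\sum_{\bb}\ \Res_{w=0}\ \Big(\sum_j jw_j\Big)^{n}\,WB_0^{K^2}\prod_{i<j}q_{ij}^{-\beta_i\beta_j}\prod_j q_{jj}^{-v(\beta_j)}B_j^{K\beta_j}\,\frac{dw_j}{w_j}\,,\]
where the sum is over the decompositions of $\beta$.
\end{result}

If $\beta_j=0$, the residue simply sets $w_j=0$. Thus the $j$-th gap opens exactly when curves of multiplicity $j$ are present. The term $\beta_1=\beta$ is \eqref{GYZ}. We do not give product formulas for the $B_j$; they are obtained from the period matrix by solving \eqref{theta}, which is a triangular linear system in each degree.

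Theorem \ref{A} rests on a solution of the second problem. For a decomposition $\bb$ define
\begin{equation}\label{Gamma}
\Gamma(\bb)=\prod_j j^{3v(\beta_j)}\rho_j^{-K\beta_j}\prod_{i<j}\Big(\frac{j+i}{j-i}\Big)^{2\beta_i\beta_j},\qquad \rho_j=\frac{2^{j-1}}{(j!)^2}\,.
\end{equation}
Let $\add\colon\prod S_{\beta_j}\to S_\beta$ send $(D_j)$ to $\sum jD_j$. Let $\D_j$ be the universal divisors, and let $\pi$ denote projection along $S$. We write $[\bb]=\prod[S_{\beta_j}]^\vir$, where $[S_\beta]^\vir$ is the class of dimension $v(\beta)$ that computes Seiberg--Witten invariants \cite{DKO,CK}. In Proposition \ref{series} we characterize a power series $\ff(w_1,w_2,\dots;\ep_1,\ep_2)$ by a Gaussian integral and a functional equation. We write $\ff(\D;T_S)$ for the result of substituting $[\D_j]$ for $w_j$ and the Chern roots of $T_S$ for $\ep_1,\ep_2$.

\begin{result}\label{B}
For every smooth projective surface $S$ and every $\beta$ we have
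\[\GW(\beta)=\sum_{\bb}\Gamma(\bb)\,\add_*\big(\exp(\pi_*\ff(\D;T_S))\cap[\bb]\big)\,.\]
If $S$ is toric, this holds in torus equivariant homology.
\end{result}

The term $\beta_1=\beta$ has the exponential shape proposed by Kleiman and Piene. The theorem can also be read as an explicit extension to all genera, for algebraic surfaces, of Taubes' relation between Gromov and Seiberg--Witten invariants \cite{Ta}.

Following Kool and Thomas \cite{KT}, we extract curve counts from the leading term at $y=1$ of a series in $y$ that counts stable pairs on a line bundle over $S$. They use the pairs supported on $S$ itself. We need all thickened pairs as well, and must control each of their contributions at $y=1$. These contributions come from a single equivariant series on $\CC^2$, as in the work of G\"ottsche, Nakajima and Yoshioka on Donaldson invariants \cite{GNY}. We compute its limit on the line $\ep_1+\ep_2=0$ by free fermions, in the spirit of \cite{NO}. We then move off this line by a blow-up equation, an idea due to Nakajima and Yoshioka \cite{NY}. The Hill curves appear through loop equations, for which we borrow from \cite{Bo,EKK,EO}. That KdV should play a role is suggested by \cite{OP,BR}. The passage from rational to arbitrary surfaces uses theorems of Gholampour and Thomas \cite{GT} and of Pardon \cite{Pa}.

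\subsection{Application to plane curves in $\PP^3$}
Let $\mathcal S\to Y$ be the projectivization of a rank $3$ vector bundle on a smooth projective variety. Let $Y_d\to Y$ be the bundle of curves of degree $d$ in the fibres, and let $Y_d(\delta)$ be the locus of $\delta$-nodal curves. When $\mathcal S$ is the universal plane in $\PP^3$ and $d\geq2$, let $N_{\delta,d}$ be the number of these curves that meet $d(d+3)/2+3-\delta$ general lines. Laarakker \cite{La} shows that $N_{\delta,d}$ is given by a polynomial $N_\delta(d)$ for $d\ge\delta$. He observes that the G\"ottsche threshold seems to suffice, and \cite{MPS} gives further evidence.

\begin{result}\label{C}
Let $H$ be the class of a line in $\PP^2$. For all $d$ we have in $H^*(Y_d)$
\[\sum_{\delta}\big[\overline{Y_d(\delta)}\big]=\sum_{d_1+2d_2+\dots=d}\Gamma(d_1H,d_2H,\dots)\,\add_*\exp\big(\pi_*\ff(\D;T_{\mathcal S/Y})\big)\,,\]
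where $\add$ is defined on $Y_{d_1}\times_YY_{d_2}\times_Y\cdots$. Moreover, $N_{\delta,d}=N_\delta(d)$ whenever $\delta\le 2d-2$.
\end{result}

\section{Preliminaries}

\subsection{Stable maps and stable pairs}
Let $X$ be the total space of a line bundle on $S$. We let $\CC^*$ scale the fibres with character $\ft$, and we set its equivariant parameter equal to $1$. Stable pairs $\OO_X\to\mathcal F$ are counted with weight $(-y)^{\chi(\mathcal F)}$, and stable maps with weight $u^{2g-2}$. We write $Z_P(S,\beta\,|\,I)$ and $Z_\GW(S,\beta\,|\,I)$ for the resulting series with insertion $I$, defined by virtual localization. Thus
\begin{equation}\label{ZGW}
Z_\GW(S,\beta\,|\,I)=\sum_g u^{2g-2}\int_{[M_g(S,\beta)]^\vir}I\cdot(1+\text{classes of positive degree})\,.
\end{equation}
For $X=S\times\CC$ the last factor is the total Chern class of the dual Hodge bundle. On both sides, the primary insertion of a point $p\in S$ is pulled back from the class $\xi=c_1(\OO(\D)|_p)$ on $S_\beta$. We put
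\[y=e^{iu}\,,\qquad \sigma=2-y-y^{-1}=u^2+O(u^4)\,,\]
and we let $R\subset\QQ((y))$ be the ring of rational functions regular at $y=1$.

The following theorem extends the correspondence of \cite{MOOP}.

\begin{theorem}[Pandharipande--Pixton {\cite[Theorems 1 and 2]{PP}}]\label{PPthm}
Let $S$ be toric and $X=S\times\CC$, and work equivariantly for the full torus. Let $I$ be a product of descendents of fixed points. Then $Z_P(S,\beta\,|\,I)$ is rational in $y$, and
\[y^{K\beta/2}Z_P(S,\beta\,|\,I)=(-iu)^{-K\beta}Z_\GW(S,\beta\,|\,\widehat I)\,.\]
Here $\widehat I$ replaces the descendents of each fixed point by a polynomial in descendents of the same point, whose coefficients depend only on $u$ and the tangent weights there. If $I=\xi^n$, then $\widehat I=I$.
\end{theorem}

Let $E$ be the exceptional curve of the blow-up $\widehat S$ of $S$ in a fixed point. Since $M_g(\widehat S,E)$ has virtual dimension $g$, the series $c=Z_\GW(\widehat S,E\,|\,1)=u^{-2}+O(1)$ has numerical coefficients. Put $\tilde c=Z_P(\widehat S,E\,|\,1)$. Then Theorem \ref{PPthm} becomes
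\begin{equation}\label{normalized}
\sP(S,\beta\,|\,I):=\tilde c^{\,K\beta}Z_P(S,\beta\,|\,I)=c^{K\beta}Z_\GW(S,\beta\,|\,\widehat I)\,.
\end{equation}

\begin{theorem}[Pardon]\label{Pardon}
Let $X$ be the total space of $K$, and let $\alpha\in H^*(S_\beta)$. Then $Z_P(S,\beta\,|\,\alpha)$ is rational in $y$ and equal to $Z_\GW(S,\beta\,|\,\alpha)$.
\end{theorem}

The statement of \cite[Theorem 1.7]{Pa} covers any family of threefolds with $c_1=0$, not necessarily proper, and any compactly supported class on its space of $1$-cycles. We recall how this gives the version above. The fixed locus in the cycle space of $X$ is homeomorphic to $S_\beta$, hence compact. So the product of $\alpha$ with a high power of the equivariant parameter lifts to a compactly supported equivariant class. Now apply Pardon's theorem to the families $(X\times(\CC^{k+1}\setminus0))/\CC^*\to\PP^k$ and localize. Theorem \ref{Pardon} is used only in Section \ref{general}.

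\subsection{The universal series}
Call a power series $\varphi(w_1,w_2,\dots;\ep_1,\ep_2)$ \emph{admissible} if it is symmetric in $\ep_1,\ep_2$ and vanishes at $w=0$. Write $\varphi_k$ for its part of degree $k$. For $m$ as above put
\[\nabla_m\varphi=\frac{\varphi(w+m\ep_1;\ep_1,\ep_2-\ep_1)}{\ep_1(\ep_2-\ep_1)}+\frac{\varphi(w+m\ep_2;\ep_1-\ep_2,\ep_2)}{(\ep_1-\ep_2)\ep_2}-\frac{\varphi(w;\ep_1,\ep_2)}{\ep_1\ep_2}\,.\]
This is the difference of the equivariant integrals $\int_{\widehat S}\varphi(w+mE;T_{\widehat S})$ and $\int_S\varphi(w;T_S)$, so it is a power series. Define $\ell_m=\prod_j\ell_{m_j}(w_j)$, where for $k\geq0$
\[\ell_k(w)=\prod_{\substack{a,b\ge1\\a+b\le k}}(w+a\ep_1+b\ep_2)\,,\qquad \ell_{-k}(w)=\prod_{\substack{a,b\ge0\\a+b<k}}(w-a\ep_1-b\ep_2)\,.\]
Then $\ell_m$ has degree $\sum m_j(m_j-1)/2$. This vanishes exactly when all $m_j\in\{0,1\}$, and we identify such $m$ with strict partitions $\mu$. Finally put $\gamma_m=\Gamma(m_1E,m_2E,\dots)$. If $g^\mu$ is the number of shifted standard tableaux of shape $\mu$, and $l(\mu)$ the number of parts, then $\gamma_\mu=2^{|\mu|-l(\mu)}(g^\mu/|\mu|!)^2$. Schur's identity \cite{Sch} therefore gives
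\begin{equation}\label{Schur}
\sum_{|\mu|=k}\gamma_\mu=\frac1{k!}\,.
\end{equation}

Given $n=(n_1,\dots,n_r)\in\ZZ_{\geq0}^r$, take an index set in which $n_j$ indices $a$ have \emph{type} $j_a=j$. Let $s_a$ be independent centred formal Gaussian variables of variance $-\hbar/j_a$. Put
\begin{equation}\label{model}
C_{ij}(s)=\frac{4s^2-(i-j)^2}{4s^2-(i+j)^2}\,,\qquad \mathcal Z_n=\mathbf E\prod_{a<b}C_{j_aj_b}(s_a-s_b)\in\QQ[[\hbar]]\,,
\end{equation}
where the expectation is applied termwise to the Taylor series. This integrand is familiar from Bethe strings in the attractive Bose gas \cite{CLR}. The leading term of $\mathcal Z_n$ has degree $\sum\binom{n_j}2$. Let $\mathcal Z_n^\circ$ be the quotient of $\mathcal Z_n$ by its leading term.

\begin{proposition}\label{series}
There is a unique admissible series $\ff=\sum_{k\ge3}\ff_k$ such that
\begin{gather}
\exp\big(-\ff(n\hbar;\hbar,-\hbar)/\hbar^2\big)=\mathcal Z_n^\circ\quad\text{for all }n\,,\label{Gauss}\\
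\sum_m x^{|m|}\,\gamma_m\,\ell_m\exp(\nabla_m\ff)=e^x\big(1+O(x^{-1})\big)\,.\label{blow}
\end{gather}
\end{proposition}

If we set $w_j=0$ for $j>r$, each homogeneous part of the left side of \eqref{blow} is a Laurent series in $x$ whose coefficients are finite sums. We prove existence in Section \ref{blowsec}. Uniqueness follows by induction on the degree from the next lemma, since \eqref{Gauss} determines $\ff|_{\ep=0}$.

\begin{lemma}\label{rigid}
Let $M$ be a module over a $\QQ$-algebra $A$. Let $g_\mu\in A$ be given for all strict partitions $\mu$, with $g_\mu$ a unit if $\mu$ has at most one part. Let $\varphi$ be a homogeneous admissible series with coefficients in $M$ such that
\[\varphi|_{\ep=0}=0\quad\text{and}\quad\sum_{|\mu|=k}g_\mu\nabla_\mu\varphi=0\ \text{ for all }k\ge0\,.\]
Then $\varphi=0$.
\end{lemma}

\begin{proof}
Suppose not, and let $\psi$ be the part of $\varphi$ of lowest degree in $\ep$. The case $k=0$ gives $\nabla_0\varphi=0$, hence $\nabla_0\psi=0$. Put
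\[\psi'=\psi(w;\ep_1,\ep_2-\ep_1)-\psi(w;\ep_1-\ep_2,\ep_2)\,.\]
In the lowest possible degree in $\ep$, the series $\nabla_\mu\varphi-\nabla_0\varphi$ equals $\sum_{j\in\mu}\partial_j\psi'/(\ep_2-\ep_1)$, where $\partial_j=\partial/\partial w_j$. So the $k$-th equation expresses $\partial_k\psi'$ linearly in the $\partial_j\psi'$ with $j<k$. Hence all $\partial_k\psi'$ vanish, and $\psi'=0$. Now $\nabla_0\psi=0$ says that $\psi(w;\ep_1,\ep_2-\ep_1)=\psi(w;\ep_1,\ep_2)$. Thus $\psi$ does not depend on $\ep_2$, nor, by symmetry, on $\ep_1$. This contradicts $\varphi|_{\ep=0}=0$.
\end{proof}

\section{Torus localization}\label{loc}

Until Section \ref{general}, $S$ is toric and $X=S\times\CC$. A $\CC^*$-fixed stable pair on $X$ is a chain of stable pairs on $S$, one for each weight. The derived dual of a stable pair on $S$ is a fractional ideal $I_Z(C)\supset\OO_S$, and this identifies the two moduli problems \cite[Appendix B]{PT2}. So the fixed pairs are the chains
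\begin{equation}\label{chain}
J_1\supset J_2\supset\dots\supset J_r\supset J_{r+1}=\OO_S\,,\qquad J_a=I_{Z_a}(C_a)\,.
\end{equation}
The divisors $D_j=C_j-C_{j+1}$ are effective, the curve class is $\sum jD_j$, and the Euler characteristic is $\sum_a(\chi(\OO_{C_a})+|Z_a|)$.

Put $\mathsf J=\sum_a\ft^{a-1}(J_a-1)$. The complex $\OO_X\to\mathcal F$ restricts on $S$ to the K-theory class $\mathsf I=1+(1-\ft^{-1})\mathsf J^\vee$. Hence the virtual tangent space is $\chi(S,\Phi)$, where $\Phi=(1-\mathsf I\,\mathsf I^\vee)/(1-\ft^{-1})$, that is,
\begin{equation}\label{Phi}
\begin{split}
\Phi&=\ft\mathsf J-\mathsf J^\vee-(1-\ft)\mathsf J\mathsf J^\vee\\
&=\sum_{a,b\le r}(\ft-1)\ft^{a-b}J_aJ_b^\vee+\sum_{a\le r}\big(\ft^{a-r}J_a-\ft^{r+1-a}J_a^\vee\big)\,.
\end{split}
\end{equation}
Let $\Phi^0$ be the same expression with all $Z_a$ empty.

Now work on $\CC^2$ with tangent weights $\ep_1,\ep_2$. For partitions $Y=(Y_1,\dots,Y_r)$, with monomial ideals $I_{Y_a}$, take $J_a=e^{w_a+\dots+w_r}I_{Y_a}$ and define
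\[N_Y=\chi(\CC^2,\Phi-\Phi^0)\,,\qquad Z(w;\ep_1,\ep_2)=\sum_Y(-y)^{|Y|}e(-N_Y)\,.\]
The character $N_Y$ has rank zero. It is a signed sum of twists of the Carlsson--Okounkov characters \cite{CO}
\[\sE(Y_b,Y_a)=\chi(\OO)-\chi(I_{Y_b},I_{Y_a})=\OO/\operatorname{Hom}(I_{Y_b},I_{Y_a})+\operatorname{Ext}^1(I_{Y_b},I_{Y_a})\,,\]
where $Y_{r+1}=\emptyset$. The part of $-N_Y$ of degree zero in $\ft$ is
\begin{equation}\label{fixedpart}
\sum_a\big(e^{w_a}\sE(Y_{a+1},Y_a)-\sE(Y_a,Y_a)\big)\,.
\end{equation}
We expand the Euler class of the remaining part as a power series in $w$ and $\ep$.

Suppose that $e^{-w_a}$ is the character of a monomial $z$. If $zI_{Y_{a+1}}\not\subset I_{Y_a}$, then $z$ contributes a trivial character to \eqref{fixedpart}, and $e(-N_Y)=0$. So when the $w_a$ are the weights of effective invariant divisors, only chains \eqref{chain} contribute to $Z$. In particular, $Z$ is compatible with setting $w_r=0$, and $Z(0;\ep)=1$.

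The torus fixed pairs have at most two legs at each vertex, so they are isolated and reduced \cite{PT1}. The $\CC^*$-fixed part of $\chi(S,\Phi^0)$ is $\sum_j\chi(\OO(D_j)-\OO)$, the virtual tangent space of $\prod S_{\beta_j}$. Call the moving part $N^0$. Virtual localization gives
\begin{equation}\label{ZP}
Z_P(S,\beta\,|\,\xi^n)=\sum_{\bb}(-y)^{\sum\chi(\OO_{C_a})}\int_{[\bb]}\xi^n\,e(-N^0)\prod_pZ(\D|_p;T_pS)\,,
\end{equation}
where $p$ runs over the fixed points of $S$.

\begin{lemma}\label{regular}
The series $f=\ep_1\ep_2\log Z$ is an admissible power series with coefficients in $y\QQ[[y]]$.
\end{lemma}

\begin{proof}
We must show that $f$ has no poles. The poles of $L=\partial_j\log Z$ come from tangent weights of Hilbert schemes of $\CC^2$, so they lie on lines $a\ep_1=b\ep_2$ with $a,b\ge0$. For equivariant line bundles $M_j$ on a projective toric surface $S$, the product $\prod_pZ(w+c_1(M)|_p;T_pS)$ is a series of equivariant integrals over the compact varieties $\prod_aS^{[k_a]}$. So its logarithm has no poles.

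Take $M_j=\OO(kC)$ and the other $M_i$ trivial, and extract the term linear in $k$. For $C$ a fibre of $\PP^1\times\PP^1$, we find that $\ep_1(L(\ep_1,\ep_2)+L(\ep_1,-\ep_2))$ has no poles. Hence $L$ has poles only on the two axes. For $C$ a line in $\PP^2$, we find that $\ep_1L(\ep_1,\ep_2)+(\ep_1-\ep_2)L(\ep_1-\ep_2,-\ep_2)$ has no poles. Hence the pole along $\ep_1=0$ is at most simple. We conclude by symmetry and $Z(0;\ep)=1$.
\end{proof}

The product over $p$ in \eqref{ZP} is therefore $\exp(\pi_*f(\D;T_S))$. We define $a_{ij}=a_{ji}\in1+y\QQ[[y]]$ by $f_2|_{\ep=0}=\frac12\sum_{i,j}w_iw_j\log a_{ij}$.

\section{The Gaussian limit}

Put $\nu_j=\frac j2\cdot\frac{1+y^j}{1-y^j}$. The differences $\nu_i-\nu_j$ lie in $R$ and vanish at $y=1$.

\begin{proposition}\label{antidiag}
We have $a_{jj}=(1-y^j)^2$, and $a_{ij}=\frac{j-i}{j}\,y^i/C_{ij}(\nu_i-\nu_j)$ for $i<j$. The restriction of $\tilde f=\sum_{k\ge3}\sigma^{k-2}f_k$ to $\ep_1+\ep_2=0$ has coefficients in $R$, and its value at $y=1$ satisfies \eqref{Gauss}.
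\end{proposition}

\begin{proof}
Specialize to $\ep_1=-\ep_2=\ep$ and $w=n\ep$. The weights of $\sE(Y_a,Y_a)$ become $\pm\ep$ times hook lengths, so they remain non-zero.

\emph{Step 1: particles.} Put $N_a=n_a+\dots+n_r$. Only partitions $Y_a$ with at most $N_a$ parts contribute. Such a partition is encoded by the set $M_a=\{Y_{a,i}+N_a-i\}\subset\ZZ_{\geq0}$ of size $N_a$. With $\mathsf m_a=\sum_{l\in M_a}e^{l\ep}$, the class of $J_a$ at the origin is $1+(e^\ep-1)\mathsf m_a$. Put $\mathsf m=\sum\ft^{a-1}\mathsf m_a$. By \eqref{Phi}, $-N_Y$ is
\begin{equation}\label{fermion}
-\frac{\ft\,\mathsf m}{e^{-\ep}-1}+\frac{\mathsf m^\vee}{e^\ep-1}+(1-\ft)\,\mathsf m\mathsf m^\vee
\end{equation}
minus its value at $Y=\emptyset$. The trivial character occurs in this difference with multiplicity $\sum_a|M_{a+1}\setminus M_a|$. So only nested sets $M_1\supset M_2\supset\cdots$ contribute. We label the $n_j$ elements of $M_j\setminus M_{j+1}$ as $l_a$, with $a$ of type $j$. Then $\mathsf m=\sum_a(1+\dots+\ft^{j_a-1})e^{l_a\ep}$.

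An element $l$ of type $j$ contributes to the linear part of \eqref{fermion}, up to terms independent of $l$, the character
\[\sum_{k=1}^l\Big(e^{k\ep}(\ft+\dots+\ft^j)-e^{-k\ep}(1+\dots+\ft^{1-j})\Big)\,.\]
Its Euler class is $(-1)^{jl}\binom{l+j/\ep}{l}$. Two elements $l_a,l_b$ of types $i,j$ contribute two terms of rank zero to the quadratic part. Dualizing one of them does not change the Euler class, and turns their sum into $e^{(l_a-l_b)\ep}(1-\ft^i)(1-\ft^{-j})$. This has Euler class $C_{ij}((l_a-l_b)\ep+\frac{i-j}2)$, which vanishes for $l_a=l_b$. Finally, $|Y|-\sum j_al_a$ is constant. So, up to a power of $y$ and a factor depending only on $n$ and $\ep$, the series $Z$ equals
\[\sum_{l_a\ge0}\ \prod_ay^{j_al_a}\binom{l_a+j_a/\ep}{l_a}\prod_{a<b}C_{j_aj_b}\Big((l_a-l_b)\ep+\frac{j_a-j_b}2\Big)\,.\]
We write this as
\begin{equation}\label{negbin}
\prod_j(1-y^j)^{-n_j(1+j/\ep)}\cdot\mathbf E\prod_{a<b}C_{j_aj_b}(s_a-s_b+\nu_{j_a}-\nu_{j_b})\,.
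\end{equation}
Here the $l_a$ are independent negative binomial variables, and $s_a=\ep l_a-jy^j/(1-y^j)$ for $a$ of type $j$. The expectation can be taken termwise on the Taylor series in $s$, since the resulting sum converges in $\QQ[[y,\ep]]$.

\emph{Step 2: the limit.} With $z=y^j$, the first cumulant of $s_a$ is $\ep z/(1-z)$, and for $k\ge2$ the $k$-th cumulant is
\[\ep^{k-1}(j+\ep)\,(z\partial_z)^{k-1}\frac z{1-z}\,.\]
Substitute $\ep=\sigma\hbar$. Then all cumulants lie in $R[\hbar]$, and the $k$-th is divisible by $\hbar^{\max(1,k-1)}$. At $y=1$ they vanish, except for the second, which becomes $-\hbar/j$. The Taylor coefficients of the product in \eqref{negbin} also lie in $R$. Hence the expectation lies in $R[[\hbar]]$, and it specializes to $\mathcal Z_n$ at $y=1$. Its leading coefficient involves only the variances and the lowest Taylor term. Up to a non-zero number it is
\begin{equation}\label{lead}
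\prod_j\Big(\frac{\sigma y^j}{(1-y^j)^2}\Big)^{\binom{n_j}2}\prod_{i<j}C_{ij}(\nu_i-\nu_j)^{n_in_j}\,,
\end{equation}
which is a unit of $R$.

Now compare with $Z=\exp(-f/\ep^2)$. The series $Z\prod(1-y^j)^{jn_j/\ep}$ has bounded pole order in $\ep$. This forces $\exp(-f_1/\ep^2)=\prod(1-y^j)^{-jn_j/\ep}$. Next, $\exp(-f_2/\ep^2)$ is the product of \eqref{lead} and $\prod(1-y^j)^{-n_j}$, with the powers of $\sigma$ removed, and divided by its leading term in $y$. This gives the $a_{ij}$. Finally, $\exp(-\tilde f(n\hbar;\hbar,-\hbar)/\hbar^2)$ is the expectation divided by its leading term. It lies in $1+\hbar R[[\hbar]]$ and specializes to $\mathcal Z_n^\circ$. As this holds for all $n$, the claim follows by polynomial interpolation.
\end{proof}

\begin{corollary}\label{constants}
There are universal non-zero series $\rho_j(y)\in\QQ((y))$ such that
\[\sP(S,\beta\,|\,\xi^n)=\sum_{\bb}\Gamma_y(\bb)\,\sigma^{\sum v(\beta_j)}\int_{[\bb]}\xi^n\,\mathsf u\,\exp(\pi_*f_{\ge3}(\D;T_S))\,.\]
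Here $\mathsf u$ is $e(-N^0)$ divided by its constant term, and
\[\Gamma_y(\bb)=\prod_j\Big(\frac{-j(1-y^j)^2}{y^j\sigma}\Big)^{v(\beta_j)}\rho_j(y)^{-K\beta_j}\prod_{i<j}C_{ij}(\nu_i-\nu_j)^{-\beta_i\beta_j}\,.\]
\end{corollary}

\begin{proof}
We have $\pi_*f_1=0$. We must collect $\tilde c^{\,K\beta}$, the power of $-y$ in \eqref{ZP}, the factor $\exp(\pi_*f_2)$ and the constant term of $e(-N^0)$. By Riemann--Roch, and because $N^0=0$ when all $D_j=0$, their product is a product of universal series raised to the powers $\beta_i\beta_j$ (for $i<j$), $v(\beta_j)$ and $K\beta_j$. The series $\rho_j(y)$ absorb the last kind, so we may ignore multiples of $K\beta_j$ in the exponents.

By \eqref{Phi}, a pair $a<b\le r+1$ with $k=b-a$ then contributes the power $(C_a-C_b)^2/2$ of
\[\frac{k^2}{(k-1)(k+1)}\quad(b\le r)\,,\qquad -\frac k{k-1}\quad(b=r+1)\]
to the constant term of $e(-N^0)$. For $k=1$ the factor $k-1$ is to be read as $-1$. For $i\le j$, the product of these numbers over $a\le i$ and $b>j$ telescopes. It equals $(-1)^ij/(j-i)$ if $i<j$, and $(-1)^{j-1}j$ if $i=j$. Multiplying by $(-y)^{-i}a_{ij}$ gives the stated factors.
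\end{proof}

The two explicit factors in $\Gamma_y$ are units of $R$. At $y=1$ they agree with the corresponding factors in \eqref{Gamma}.

\section{The blow-up equation}\label{blowsec}

\begin{lemma}\label{GWblow}
Let $\widehat S$ be the blow-up of $S$ in a fixed point $p$, and let $I$ be a polynomial in descendents of the other fixed points. Then
\[\sum_{k\in\ZZ}x^kZ_\GW(\widehat S,\beta+kE\,|\,I)=e^{cx}\big(Z_\GW(S,\beta\,|\,I)+O(x^{-1})\big)\,.\]
\end{lemma}

\begin{proof}
We argue as in \cite{Hu}. Degenerate $S$ equivariantly to $\widehat S\cup\PP^2$, with $E$ glued to a line $H$. Blowing up the section through $p$ gives a degeneration of $\widehat S$ to $\widehat S\cup\widehat{\PP}{}^2$. Apply the degeneration formula \cite{Li} to both families, keeping $I$ on the first component. The total Chern class of the dual Hodge bundle is multiplicative under gluing.

Consider connected maps to $\widehat{\PP}{}^2$ relative to $H$, of genus $g$ and class $dH+kE$, with $l$ contact points. Their moduli space is proper of virtual dimension $g-1+2d+k+l$. The integrand consists of a Hodge class of degree at most $g$ and $l$ classes on $H$ of degree at most $1$. So the integral vanishes unless $2d+k\le1$. The same count applies to $\PP^2$, with $k=0$.

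Hence nothing contributes on $\PP^2$, and $Z_\GW(S,\beta\,|\,I)$ is the series of $\widehat S$ relative to $E$ without contact points. On $\widehat{\PP}{}^2$, the contributing components with $d=0$ have class $E$, and they produce the factor $e^{cx}$. Those with $d>0$ have $k<0$.
\end{proof}

\begin{proposition}\label{limit}
Each $\rho_j(y)$ is a unit of $R$, with $\rho_j(1)=\rho_j$. The series $\tilde f=\sum_{k\geq3}\sigma^{k-2}f_k$ has coefficients in $R$, and $\ff=\tilde f|_{y=1}$ satisfies \eqref{Gauss} and \eqref{blow}.
\end{proposition}

\begin{proof}
Take $S=\PP^2$, an invariant line $H$ through $p$ with normal weight $\ep_1$ at $p$, a non-zero $n\in\ZZ_{\ge0}^r$, and $\beta=|n|H$. By Lemma \ref{GWblow} and \eqref{normalized},
\begin{equation}\label{PTblow}
\sum_kx^k\,\sP(\widehat S,\beta+kE\,|\,I)=e^x\big(\sP(S,\beta\,|\,I)+O(x^{-1})\big)
\end{equation}
for every polynomial $I$ in the stable pair descendents of the two other fixed points.

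The descendents of a fixed point determine the character of a fixed pair in the chart around that point, and hence the monomial ideals $J_a$ in that chart. For bounded powers of $x$ and $y$, only finitely many fixed pairs occur in \eqref{PTblow}. By interpolation in $I$, the identity therefore remains true with $I=1$ if on both sides we keep only the pairs that agree, near the two other points, with the chain $J_a=\OO((n_a+\dots+n_r)H)$.

On $S$ these pairs have $D_j=n_jH$. On $\widehat S$ they have $D_j=n_jH+m_jE$ with $m_j\ge-n_j$, where $H$ now means the total transform. The partitions at $p$, respectively at the two fixed points of $E$, are unrestricted. We divide by the total contribution of $S$. For an equivariant line bundle $M$ on $S$, the Euler class of $\chi(S,M)-\chi(\widehat S,M(kE))$ is $\ell_k(c_1(M)|_p)$. So, grouping factors as in Corollary \ref{constants}, we obtain at $w=n\ep_1$ the identity
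\[\sum_mx^{|m|}\gamma_m(y)\,\sigma^{-\deg\ell_m}\,\ell_m\,\mathsf u_m\exp(\nabla_mf_{\ge3})=e^x\big(1+O(x^{-1})\big)\,.\]
Here $\gamma_m(y)=\Gamma_y(m_1E,m_2E,\dots)$, and $\mathsf u_m\in\QQ[[w,\ep]]$ has constant term $1$ and does not depend on $n$ or $y$. We may sum over all $m$, since $\ell_m$ vanishes at $w=n\ep_1$ if some $m_j<-n_j$. As $n$ is arbitrary, the identity holds for all $w$. Rescaling $w$ and $\ep$ by $\sigma$ gives
\begin{equation}\label{blowy}
\sum_mx^{|m|}\gamma_m(y)\,\ell_m\,\mathsf u_m(\sigma w,\sigma\ep)\exp(\nabla_m\tilde f)=e^x\big(1+O(x^{-1})\big)\,.
\end{equation}

In degree zero, \eqref{blowy} says that $\sum_{|\mu|=k}\gamma_\mu(y)=1/k!$. The term $\mu=(k)$ is $\rho_k(y)$. The other terms involve only units of $R$ and the $\rho_j(y)$ with $j<k$. By induction and \eqref{Schur}, we have $\rho_k(y)\in R$ and $\rho_k(1)=\rho_k\ne0$. So all $\gamma_m(y)$ are units of $R$, with value $\gamma_m$ at $y=1$.

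Suppose that $\tilde f_e$ has coefficients in $R$ for all $e<d$. Multiply \eqref{blowy} by $e^{-x}$ and take the part of degree $d-2$, modulo $R$. What remains on the left is
\[e^{-x}\sum_\mu x^{|\mu|}\gamma_\mu(y)\nabla_\mu\tilde f_d\,.\]
It contains no negative powers of $x$, so it vanishes modulo $R$. By Proposition \ref{antidiag}, so does $\tilde f_d|_{\ep=0}$. Lemma \ref{rigid}, applied to the $R$-module $\QQ((y))/R$, shows that $\tilde f_d$ has coefficients in $R$. Finally set $y=1$ in \eqref{blowy}.
\end{proof}

This also completes the proof of Proposition \ref{series}.

\section{Universality}

\subsection{Toric surfaces}
\begin{proof}[Proof of Theorem \ref{B} for toric $S$]
The scheme $S_\beta$ is a projective space, so it suffices to compare the equivariant integrals of $\xi^n$. Let $\sP_e$ be the part of $\sP(S,\beta\,|\,\xi^n)$ of degree $e$ in the equivariant parameters of $S$. The virtual dimension of $M_g(S,\beta)$ is $g-1-K\beta$. By \eqref{ZGW} and \eqref{normalized}, $\sigma^{e-n}\sP_e$ is regular at $y=1$, and its value there is the degree $e$ part of $\int_{\GW(\beta)}\xi^n$.

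In Corollary \ref{constants}, the part of $\mathsf u\exp(\pi_*f_{\geq3})$ that contributes to $\sP_e$ has degree $k=e-n+\sum v(\beta_j)$. In $\sigma^{e-n}\sP_e$ it is multiplied by $\sigma^k\,\Gamma_y(\bb)$. By Proposition \ref{limit}, and since $\mathsf u$ does not depend on $y$, this product specializes at $y=1$ to the degree $k$ part of $\Gamma(\bb)\exp(\pi_*\ff)$.
\end{proof}

\begin{remark}
This already proves Theorem \ref{B} for rational surfaces. Such a surface, if different from $\PP^2$, is a blow-up of a Hirzebruch surface, and it deforms to a toric surface by moving the centres. A class with $v(\beta_j)\geq0$ is effective if and only if it has non-negative degree on a general fibre of the ruling. So the integrals of $\xi^n$ over both sides are invariant under the deformation.
\end{remark}

\subsection{Arbitrary surfaces}\label{general}
\begin{proof}[Proof of Theorem \ref{B}]
Let $X$ now be the total space of $K$. As in Section \ref{loc}, the $\CC^*$-fixed locus of the space of stable pairs is the union of the nested Hilbert schemes of chains \eqref{chain}. The virtual tangent bundle is $R\pi_*\Phi$, with $\ft$ replaced by $K\ft$. Its fixed part is the virtual tangent bundle of the nested Hilbert scheme in \cite{GT}. The virtual class depends only on this K-theory class. By \cite[Theorem 5]{GT} and its version for longer chains, it pushes forward to
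\[\prod_ac_{k_a+k_{a+1}}\big(R\pi_*\OO(\D_a)-R\mathcal{H}om_\pi(\mathcal I_{a+1},\mathcal I_a(\D_a))\big)\cap\Big[\prod_aS^{[k_a]}\Big]\times[\bb]\,,\]
where $k_a=|Z_a|$ and the $\mathcal I_a$ are the universal ideals. Take the factor $e(-N^0)$ out of the localization integrand, integrate over $\prod S^{[k_a]}$, and sum over the $k_a$ with weight $(-y)^{\sum k_a}$. We claim that the result is
\begin{equation}\label{fprime}
\exp(\pi_*f'(\D;T_S))\,,\qquad f'=\sum_k(1-\ep_1-\ep_2)^{2-k}f_k\,.
\end{equation}

The integral makes sense for arbitrary line bundles on $S\times B$ in place of the $\OO(\D_j)$, over any base $B$. We use the recursion of \cite[Proposition 3.1]{EGL}. It extends to products of Hilbert schemes and to these Ext classes \cite[\S5]{GNY}, and it works relative to a base \cite[\S5]{La}. It shows that each coefficient is a universal polynomial in the classes $\pi_*\varphi$. Here $\varphi$ is a monomial of degree at least $2$, equal to a monomial in the $\D_j$ times one of $1$, $K$, $K^2$, $c_2(S)$.

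For $S$ toric and $\D_j=\beta_j+w_j$ with $w_j\in H^2(B)$, localization proves \eqref{fprime}: the weight of $K\ft$ at a fixed point is $1-\ep_1-\ep_2$, and $N_Y$ has rank zero. The same holds for disjoint unions of toric surfaces, each with its own classes $w_j$. The numbers $\beta_i\beta_j$, $K\beta_j$, $K^2$ and $c_2$ are linearly independent on toric surfaces. Hence the $\pi_*\varphi$ are linearly independent functions of $(S,\bb,w)$. They are additive under disjoint union, so on disjoint unions they satisfy no polynomial relation. This proves the claim.

The twist by $K$ changes the exponents in the proof of Corollary \ref{constants} only by multiples of the $K\beta_j$. So for $\alpha\in H^{2n}(S_\beta)$ we have
\[\sigma^{-K\beta}Z_P(S,\beta\,|\,\alpha)=\sum_{\bb}\Gamma'_y(\bb)\,\sigma^{\sum v(\beta_j)}\int_{[\bb]}\alpha\,\mathsf u'\exp(\pi_*f'_{\ge3}(\D;T_S))\,.\]
Here $\mathsf u'=1+\cdots$ does not depend on $y$, and $\Gamma_y'$ is $\Gamma_y$ with other universal series $\rho_j'(y)$. By Theorem \ref{Pardon} and \eqref{ZGW}, $\sigma^{-n}$ times the left side lies in $R$, with value $\int_{\GW(\beta)}\alpha$ at $y=1$.

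Apply this first to $\beta=kE$ on the blown-up plane, with $\alpha=1$. The only stable map of genus $1-k$ consists of $k$ copies of $E$. So $\sum_{|\mu|=k}\Gamma'_y(\mu E)$ lies in $R$ and has value $1/k!$. As before, it follows that $\rho'_j(y)\in R$ and $\rho'_j(1)=\rho_j$. Moreover, for $k\ge3$ the series $\sigma^{k-2}f'_k$ is the sum of $\tilde f_k$ and of multiples of $\sigma^{k-e}\tilde f_e$ with $3\le e<k$. It therefore specializes to $\ff_k$. We conclude as in the toric case.
\end{proof}

\section{Hill curves}

Write $\ff=F+(\ep_1+\ep_2)U+(\ep_1+\ep_2)^2V+\ep_1\ep_2G+\cdots$, where $F,U,V,G$ are series in $w$. We put $F_{ij}=\partial_i\partial_jF$ and $U_j=\partial_jU$.

\begin{proposition}\label{periods}
Set $w_j=0$ for $j>r$. For the Hill curve with small actions $w_1,\dots,w_r>0$, the quantities \eqref{qW} are
\[q_{jj}=\frac{w_j}{j^3}e^{-F_{jj}}\,,\qquad q_{ij}=\Big(\frac{j-i}{j+i}\Big)^2e^{-F_{ij}}\quad(i\neq j)\,,\qquad W=e^{12G}\,.\]
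\end{proposition}

\begin{proof}[Proof of Theorem \ref{A}]
Put $B_0=e^{V-G}$ and $B_j=\rho_j^{-1}e^{F_{jj}/2-U_j}$. At $\ep=0$ we have
\[\nabla_m\ff=-\tfrac12\sum F_{ij}m_im_j+\sum U_jm_j-V+G\,,\]
so \eqref{blow} becomes \eqref{theta}. Conversely, \eqref{theta} determines the $B_j(0)$ successively. Let $b_j$ be the part of $\log B_j$ of a given positive degree. Then \eqref{theta} expresses $\sum_{|\mu|=k}\gamma_\mu(b_0+\sum_{j\in\mu}b_j)$, for each $k\geq0$, in terms of the $q_{ij}$ and of parts of lower degree. This system is triangular, so the solution is unique.

Let $p_g=q=0$. If $v(\beta_j)\ge 0$, then $[S_{\beta_j}]^\vir$ is the class of a linear subspace of $|\beta_j|$ of dimension $v(\beta_j)$, and otherwise it is zero. With $w_j$ the hyperplane class, we have $[\D_j]=\beta_j+w_j$ and $\add^*\xi=\sum jw_j$. Since $c_2=12-K^2$,
\[\pi_*\ff(\D;T_S)=\tfrac12\sum F_{ij}\,\beta_i\beta_j-\sum U_j\,K\beta_j+(V-G)K^2+12G\,.\]
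Now insert this in Theorem \ref{B} and use Proposition \ref{periods}.
\end{proof}

The rest of this section proves Proposition \ref{periods}.

\subsection{Loop equations}
Let $\langle\ \rangle$ be the normalized expectation for the weight in \eqref{model}. Put
\[J(p)=\sum_a\Big(\frac1{p-s_a-j_a/2}-\frac1{p-s_a+j_a/2}\Big)\,,\qquad L(p)=p^2+2\hbar J(p)\,,\]
expanded in powers of the $s_a$. The factors $C_{jj}$ supply squared Vandermonde determinants, so \eqref{model} is a formal Hermitian multi-matrix model with a double trace interaction. It therefore has a 't Hooft expansion at fixed $w_j=\hbar n_j$ (cf.\ \cite[\S2]{Bo}): the $k$-th cumulant of $J$ is $\hbar^{k-2}$ times a power series in $w$ and $\hbar^2$. We write
\[\langle L\rangle=\lambda+\hbar^2\lambda_1+\cdots\,,\qquad \langle J(p)J(p')\rangle_c+\frac1{(p-p')^2}=\sB(p,p')+O(\hbar^2)\,.\]
By the symmetry $s_a\mapsto-s_a$, the function $\lambda=p^2+O(p^{-2})$ is even.

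Let $\vartheta=\sum w_j\partial_j$. At fixed $n$ we have
\[\hbar\partial_\hbar\log\mathcal Z_n^\circ=-\frac1{2\hbar}\Big\langle\sum j_as_a^2\Big\rangle-\frac12\sum n_j^2\,,\]
and $\log\mathcal Z_n^\circ=-F/\hbar^2+G+O(\hbar^2)$ by \eqref{Gauss}. The coefficient of $p^{-4}$ in $J$ is $\sum(3j_as_a^2+j_a^3/4)$. Hence
\begin{equation}\label{Euler}
\vartheta F_{ij}=\delta_{ij}-\tfrac1{12}\,\partial_i\partial_j\Res_{\infty}p^3\lambda\,dp\,,\qquad \vartheta G=\tfrac1{12}\Res_\infty p^3\lambda_1\,dp\,.
\end{equation}

Fix a type $j$. For a function $\varphi(p)$ write $\varphi^\pm(s)=\varphi(s\pm j/2)$, and call a Laurent series in $s$ \emph{regular} if it has no negative powers. Then $L^++L^-$ is regular, and $L^+-L^-$ has polar part $4\hbar\sum_{j_a=j}(s-s_a)^{-1}$. Integration by parts along the vector field $\sum_{j_a=j}(s-s_a)^{-1}\partial/\partial s_a$ shows that, for every observable $O$,
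\[\big\langle(L^+-L^-)^2\,O\big\rangle+16\hbar^2\Big\langle\sum_{j_a=j}\frac{\partial O/\partial s_a}{s-s_a}\Big\rangle\]
is regular. Take $O=1$ and $O=J(p')$, and expand in $\hbar$. With $\Delta_j=\lambda^+-\lambda^-$, we find that the following expressions are regular:
\begin{align}
&\lambda^++\lambda^-\,,&&\Delta_j^2\,;\label{L0}\\
&\sB^++\sB^-\,,&&\Delta_j\cdot(\sB^+-\sB^-)\,;\label{L2}\\
&\lambda_1^++\lambda_1^-\,,&&\Delta_j\cdot(\lambda_1^+-\lambda_1^-)-8\,\sB(s+\tfrac j2,s-\tfrac j2)\,.\label{L1}
\end{align}
In \eqref{L2} the shifts act on the first variable. In \eqref{L1} we have also used that the variance of $J^++J^-$ is regular.

These equations imply convergence. Fix a small $\varrho>0$, and work in the Banach algebra of Laurent series that converge absolutely on $|s|=\varrho$. Let $4\psi_j$ be the polar part of $\Delta_j$. Then $\Delta_j=2js+4\psi_j+\Lambda_j(\psi_1,\dots,\psi_r)$, where $\Lambda_j$ is a bounded linear operator with regular values. Writing $(\ )_-$ for the polar part, \eqref{L0} reads
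\[\psi_j=\frac{w_j}s-\frac{\big((4\psi_j+\Lambda_j\psi)^2\big)_-}{16js}\,.\]
By the implicit function theorem, its formal solution converges for small $w$. Equations \eqref{L2} and \eqref{L1} are linear in the polar parts of $\sB$ and $\lambda_1$, which have no term in $s^{-1}$. After division by $s$, their operators are small perturbations of invertible diagonal ones. So for small $w$, the series $\lambda$, $\sB$ and $\lambda_1$ converge outside the discs of radius $2\varrho$ around the points $\pm j/2$. By \eqref{Euler}, the series $F_{ij}$ and $G$ converge as well.

\subsection{The spectral curve}
The function $\Delta_j^2$ is holomorphic, even and real, and it is close to $4j^2s^2$. If $w_j=0$ then $\psi_j=0$, so $\Delta_j$ is regular and odd. Hence $\Delta_j^2(0)=16jw_j(1+O(w))$. For small $w_j>0$, the function $\Delta_j^2$ therefore has two simple zeros $\pm ih_j$ near $0$, with $h_j^2\sim4w_j/j$.

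Remove small discs around the points $\pm j/2$ from the $p$-sphere. For each $j$, glue in the annulus $\{(s,z):z^2=\Delta_j^2(s)\}$, attaching its two ends $z=\pm\Delta_j(s)$ by $p=s\pm j/2$. We get a compact Riemann surface $\Sigma$ of genus $r$. Equivalently, $\Sigma$ is the $p$-sphere with the slits $\pm j/2+i[-h_j,h_j]$ glued in pairs. Let $\mathsf a_j$ run counterclockwise around the slit at $j/2$, and let the dual cycle $\mathsf b_j$ join the two slits.

By \eqref{L0}, $\lambda$ extends to a function on $\Sigma$ whose only pole is a double pole at $\infty$. So $\Sigma$ is hyperelliptic, with involution $p\mapsto-p$. Its finite Weierstrass points are $p=0$ and the two points $s=0$ of each annulus. The branch points $e_i$ are real, and $\mathsf a_j$ lies over a gap of length $|\Delta_j^2(0)|^{1/2}$. The differential $dp$ extends too. It has a double pole at $\infty$, simple zeros at the ends of the slits, no $\mathsf a$-periods, and integral $\frac12$ over each band. Moreover $\oint_{\mathsf a_j}\lambda\,dp=4\pi iw_j$. So $\Sigma$ is the Hill curve with actions $w_j$.

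By \eqref{L2}, $\sB\,dp\,dp'$ extends holomorphically over the annuli. It has no $\mathsf a$-periods, so it is the Bergman kernel of $\Sigma$. By \eqref{L1}, $\lambda_1dp$ is a meromorphic differential without $\mathsf a$-periods, whose only poles are the zeros of $dp$.

\subsection{The period matrix}
We take all derivatives in $w$ at fixed $p$. By \eqref{L0}, the differentials $\omega_j=\frac12\partial_j\lambda\,dp$ are holomorphic, and $\oint_{\mathsf a_i}\omega_j=2\pi i\delta_{ij}$. So $\log q_{ij}=\operatorname{Re}\oint_{\mathsf b_i}\omega_j$. The differential
\[\Omega=(\lambda-\vartheta\lambda)\,dp\]
has no $\mathsf a$-periods, and its only pole is at $\infty$, with principal part $p^2dp$. Riemann's bilinear relation gives
\[\oint_{\mathsf b_i}\Omega=-\tfrac13\Res_\infty p^3\omega_i=-\tfrac16\,\partial_i\Res_\infty p^3\lambda\,dp\,.\]
We have $\partial_j\Omega=-2\vartheta\omega_j$. Together with \eqref{Euler}, this gives $\vartheta\log q_{ij}=\delta_{ij}-\vartheta F_{ij}$. So $q_{ij}\,w_j^{-\delta_{ij}}e^{F_{ij}}$ is constant along rays, and it remains to find its limit as $w\to0$.

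The function $\operatorname{Re}\int_\infty^p\omega_j$ is odd, harmonic off the slits and constant on each slit. Its value on the slit at $i/2$ is $\frac12\log q_{ij}$. Away from the slits it tends to $\log|(2p-j)/(2p+j)|$. For $i\ne j$ it has no flux around the slit at $i/2$, so its value there is its mean over a confocal ellipse. This gives $q_{ij}\to(j-i)^2/(j+i)^2$. For $i=j$ we first subtract the Green function of the slit, which has logarithmic capacity $h_j/2$. This gives $q_{jj}\sim h_j^2/4j^2\sim w_j/j^3$. The first two formulas of Proposition \ref{periods} follow.

\subsection{The series $G$}
The following computation is modelled on those for the two-matrix model in \cite{EKK,EO}. In a local coordinate $\zeta$, write the Bergman kernel as $((\zeta-\zeta')^{-2}+b(\zeta)+O(\zeta-\zeta'))\,d\zeta\,d\zeta'$. Then $6b$ transforms like the Schwarzian derivative $\{\cdot,\zeta\}$. Hence
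\[\Theta=\Big(2b-\frac{\{p,\zeta\}+\{\lambda,\zeta\}}6\Big)d\zeta^2-\frac1{12}\Big(d\log\frac{dp}{d\lambda}\Big)^2\]
is a quadratic differential, and $\Psi=\Theta/(dp\,d\lambda)$ is a meromorphic function on $\Sigma$. Its poles lie among $\infty$ and the zeros of $dp$ and $d\lambda$.

At a zero of $dp$, choose $\zeta$ with $p=p_0+\zeta^2$, and write $\lambda=\lambda_0+\alpha_1(\zeta+\alpha_2\zeta^2+\alpha_3\zeta^3+\cdots)$. A direct expansion gives
\begin{equation}\label{Theta}
\Theta=\Big(\frac1{6\zeta^2}+\frac{\alpha_2}{3\zeta}+2b(0)+O(\zeta)\Big)d\zeta^2\,,\qquad
\alpha_1\Psi=\frac1{12\zeta^3}+\frac{b(0)-\alpha_3/4}{\zeta}+O(1)\,.
\end{equation}
On the other hand, \eqref{L1} gives
\[\alpha_1\lambda_1\,dp=-\Big(\frac1{4\zeta^4}+\frac{b(0)-\alpha_3/4}{\zeta^2}+O(1)\Big)d\zeta\,.\]
So $\lambda_1dp-d\Psi$ is holomorphic at the zeros of $dp$. Apply \eqref{Euler}, the bilinear relation for $\Omega$ and $\lambda_1dp$, and the residue theorem. We get
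\[4\vartheta G=-\sum_{dp=0}\Res\Big(\int\Omega\Big)d\Psi=\sum_{dp=0}\Res\Psi\Omega=-\Res_\infty\Psi\Omega-\sum_{i=0}^{2r}\Res_{e_i}\Psi\Omega\,.\]

At $\infty$ we have $\Theta=(\frac16p^{-2}+O(p^{-4}))\,dp^2$, so $\Res_\infty\Psi\Omega=-\frac1{12}$. Near $e_i$ we have $\lambda=e_i+\kappa_i(p-p_i)^2+O((p-p_i)^4)$, where $p_i\in\frac12\ZZ$ does not depend on $w$ and $\kappa_i=P'(e_i)/Q(e_i)^2$. Use the coordinate $\zeta=\sqrt{\lambda-e_i}$, and put $b_i=b(0)$. As $\Theta$ is symmetric in $p$ and $\lambda$, its expansion in \eqref{Theta} applies here, with $\alpha_2=0$. Therefore
\[\Res_{e_i}\Psi\Omega=b_i(e_i-\vartheta e_i)+\tfrac1{12}(1-\vartheta\log\kappa_i)\,.\]

The Bergman tau function is defined by $\partial\log\tau_B/\partial e_i=-b_i/2$. For hyperelliptic curves it equals $\tau_B=\det(\mathsf A)\operatorname{Disc}(P)^{1/8}$, where $\operatorname{Disc}(P)=\prod_{i<k}(e_i-e_k)^2$; this is the formula of \cite{KK}, with one branch point sent to infinity. It is homogeneous of degree $r/4$ in the $e_i$. Hence
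\[4\vartheta G=\frac r3-2\vartheta\log\tau_B+\frac1{12}\vartheta\log\prod_i\kappa_i\,.\]
So the product of $e^{24G}$ and
\[\frac{|\tau_B|^{12}}{\prod_i|\kappa_i|^{1/2}\prod_jw_j^2}=\frac{\big|\det(\mathsf A)^{12}\operatorname{Disc}(P)\prod_iQ(e_i)\big|}{\prod_jw_j^2}\]
is constant along rays. As $w\to0$, the $j$-th gap shrinks to $j^2/4$, with length asymptotic to $4\sqrt{jw_j}$. At both of its ends, $|\kappa_i|$ is asymptotic to $j^2$ divided by this length. Also $\det\mathsf A$ tends to a non-zero multiple of a Vandermonde determinant. So the displayed quotient has a non-zero limit, independent of the ray. This proves $W=e^{12G}$, and completes the proof of Proposition \ref{periods}.\qed

\section{Application: plane curves in $\PP^3$}

\begin{proof}[Proof of Theorem \ref{C}]
Integral plane curves of degree $e$ and geometric genus $h$ form a family of dimension $3e+h-1$, whose general members are nodal \cite{CH}. A cover of genus $g'$ and degree $k>1$ of such a curve satisfies $3ke+g'-1>3e+h-1$. Hence the image of $M_g(\PP^2,dH)$ in $|dH|$ has dimension at most $3d+g-1$, which is the virtual dimension. Its components of this dimension are those of the closure of the $\delta$-nodal locus, where $\delta=\binom{d-1}2-g$. Over a general point of such a component the only stable map is the normalization, and it is unobstructed. So $\GW(dH)$ is the sum over $\delta$ of the classes of these closures, also equivariantly.

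Equivariant cohomology for $\mathrm{PGL}_3$ injects into that for its maximal torus. So Theorem \ref{B} for $\PP^2$ holds $\mathrm{PGL}_3$-equivariantly. Pulling back to $Y$ gives the formula.

Every term with $d_1\neq d$ is supported on the locus of non-reduced curves, which has codimension $2d-1$. So for $\delta\le2d-2$, the class $[\overline{Y_d(\delta)}]$ is the degree $\delta$ part of $\exp(\pi_*\ff(\D,0,\dots;T_{\mathcal S/Y}))$. The proof of \cite[Proposition 6.1]{La} shows that $N_{\delta,d}$ is the intersection number of $[\overline{Y_d(\delta)}]$ with the divisors of curves meeting the lines. This part of the argument uses only that $Y_d(\delta)$ has pure codimension $\delta$. By the proof of \cite[Corollary 6.5]{La}, the intersection number of a universal class with these divisors is a polynomial in $d$. Our polynomial agrees with $N_\delta(d)$ for large $d$, so the two are equal.
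\end{proof}

\section{Low degree checks}

The computations in this section are not used in the proofs. From \eqref{Gauss} we find
\[F=\sum_j\frac{w_j^3}{j^3}-\sum_{i\ne j}\frac{16j\,w_i^2w_j}{(i^2-j^2)^2}+\cdots\,,\qquad G=\sum_j\frac{w_j}{j^3}+\cdots\,.\]

\subsection*{One open gap}
Let $w_j=0$ for $j>1$, and put $q=q_{11}$. Then $\Sigma=\CC^*/q^\ZZ$. Up to sign and a translation of $\lambda$, we have
\[\lambda=\sum_{k\geq1}\frac{k(z^k+q^kz^{-k})}{1-q^k}\,,\qquad dp=\lambda\,\frac{dz}z\,.\]
So $w_1=\sum k^2q^k/(1-q^k)^2=DG_2(q)$. Equation \eqref{theta} gives
\[B_0=1-q-5q^2+\cdots\,,\qquad B_1=1+5q+2q^2+\cdots\,,\]
as in \cite{Go}. Moreover $\ff_3=w_1(w_1-\ep_1)(w_1-\ep_2)$, which is the classical class of the locus of singular points.

\subsection*{The first step beyond the threshold}
Let $T_\delta(d)$ be the node polynomial of $\PP^2$, that is, the right side of \eqref{GYZ}. For $d\ge2$ and $\delta=2d-1$, the only other decomposition that contributes is $\beta_1=(d-2)H$, $\beta_2=H$. It has $\Gamma=8\cdot9^{d-2}$, so
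\[N^{d,2d-1}=T_{2d-1}(d)+32\cdot9^{d-2}\binom n2\,,\qquad n=\binom d2+1\,.\]
The known node polynomials give $T_3(2)=-32$ and $T_5(3)=-1728$. The corrections are $32$ and $1728$, as they must be, since there are no $3$-nodal conics or $5$-nodal cubics.

\subsection*{Conics}
Let $w_j=0$ for $j\ne2$, and put $q=q_{22}$. Then $w_2=8DG_2(q)$, and \eqref{theta} gives
\[B_0=1-17q+139q^2+\cdots\,,\qquad 2/B_2=1-37q+1367q^2+\cdots\,.\]
For $\delta=3,4,5$, the term $\beta_2=H$ in Theorem \ref{A} equals $32$, $-480$ and $4032$. These numbers cancel $T_3(2)=-32$, $T_4(2)=480$ and $T_5(2)=-4032$.

\subsection*{Surfaces of general type}
Let $S$ be minimal of general type with $p_g>0$. Its only non-zero Seiberg--Witten invariants are $1$ for the class $0$ and $(-1)^{\chi(\OO_S)}$ for the class $K$ \cite{DKO,CK}. Theorem \ref{B} gives
\[N(2K,0)=(-1)^{\chi(\OO_S)}2^{K^2}\,,\qquad N(3K,0)=9^{K^2}\big(2^{K^2}+(-1)^{\chi(\OO_S)}\big)\,.\]
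These are the unramified spin Hurwitz numbers of degrees $2$ and $3$ of a curve of genus $K^2+1$ \cite{Gu}, as expected from localization to a smooth canonical curve.

\begin{thebibliography}{MOOP}
\bibitem[BD]{BD} F. Bastianelli and T. Dedieu, \emph{The G\"ottsche conjecture and the G\"ottsche--Yau--Zaslow formula}, arXiv:2611.20847.
\bibitem[Bo]{Bo} G. Borot, \emph{Formal multidimensional integrals, stuffed maps, and topological recursion}, arXiv:1307.4957.
\bibitem[BR]{BR} A. Buryak and P. Rossi, \emph{Double ramification cycles and quantum integrable systems}, Lett. Math. Phys. 106 (2016).
\bibitem[CH]{CH} L. Caporaso and J. Harris, \emph{Counting plane curves of any genus}, Invent. Math. 131 (1998).
\bibitem[CK]{CK} H.-L. Chang and Y.-H. Kiem, \emph{Poincar\'e invariants are Seiberg--Witten invariants}, Geom. Topol. 17 (2013).
\bibitem[CLR]{CLR} P. Calabrese, P. Le Doussal and A. Rosso, \emph{Free-energy distribution of the directed polymer at high temperature}, Europhys. Lett. 90 (2010).
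\bibitem[CO]{CO} E. Carlsson and A. Okounkov, \emph{Exts and vertex operators}, Duke Math. J. 161 (2012).
\bibitem[CP]{CP} Y. Cooper and R. Pandharipande, \emph{A Fock space approach to Severi degrees}, Proc. Lond. Math. Soc. 114 (2017).
\bibitem[DKO]{DKO} M. D\"urr, A. Kabanov and C. Okonek, \emph{Poincar\'e invariants}, Topology 46 (2007).
\bibitem[EGL]{EGL} G. Ellingsrud, L. G\"ottsche and M. Lehn, \emph{On the cobordism class of the Hilbert scheme of a surface}, J. Algebraic Geom. 10 (2001).
\bibitem[EKK]{EKK} B. Eynard, A. Kokotov and D. Korotkin, \emph{Genus one contribution to free energy in Hermitian two-matrix model}, Nuclear Phys. B 694 (2004).
\bibitem[EO]{EO} B. Eynard and N. Orantin, \emph{Invariants of algebraic curves and topological expansion}, Commun. Number Theory Phys. 1 (2007).
\bibitem[GNY]{GNY} L. G\"ottsche, H. Nakajima and K. Yoshioka, \emph{Instanton counting and Donaldson invariants}, J. Differential Geom. 80 (2008).
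\bibitem[G\"o]{Go} L. G\"ottsche, \emph{A conjectural generating function for numbers of curves on surfaces}, Comm. Math. Phys. 196 (1998).
\bibitem[GT]{GT} A. Gholampour and R. P. Thomas, \emph{Degeneracy loci, virtual cycles and nested Hilbert schemes II}, Compos. Math. 156 (2020); arXiv:1902.04128.
\bibitem[Gu]{Gu} S. Gunningham, \emph{Spin Hurwitz numbers and topological quantum field theory}, Geom. Topol. 20 (2016).
\bibitem[Hu]{Hu} J. Hu, \emph{Gromov--Witten invariants of blow-ups along points and curves}, Math. Z. 233 (2000).
\bibitem[KaP]{KaP} T. Kappeler and J. P\"oschel, \emph{KdV \& KAM}, Springer, 2003.
\bibitem[KK]{KK} A. Kokotov and D. Korotkin, \emph{Tau-functions on Hurwitz spaces}, Math. Phys. Anal. Geom. 7 (2004).
\bibitem[KP]{KP} S. Kleiman and R. Piene, \emph{Node polynomials for families: methods and applications}, Math. Nachr. 271 (2004).
\bibitem[KS]{KS} S. Kleiman and V. Shende, \emph{On the G\"ottsche threshold}, with an appendix by I. Tyomkin, arXiv:1204.6254.
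\bibitem[KST]{KST} M. Kool, V. Shende and R. P. Thomas, \emph{A short proof of the G\"ottsche conjecture}, Geom. Topol. 15 (2011).
\bibitem[KT]{KT} M. Kool and R. P. Thomas, \emph{Reduced classes and curve counting on surfaces I, II}, Algebr. Geom. 1 (2014).
\bibitem[La]{La} T. Laarakker, \emph{The Kleiman--Piene conjecture and node polynomials for plane curves in $\PP^3$}, arXiv:1710.02085.
\bibitem[Li]{Li} J. Li, \emph{A degeneration formula of GW-invariants}, J. Differential Geom. 60 (2002).
\bibitem[Mi]{Mi} G. Mikhalkin, \emph{Enumerative tropical algebraic geometry in $\mathbb R^2$}, J. Amer. Math. Soc. 18 (2005).
\bibitem[MO]{MO} V. A. Marchenko and I. V. Ostrovskii, \emph{A characterization of the spectrum of the Hill operator}, Mat. Sb. 97 (1975).
\bibitem[MOOP]{MOOP} D. Maulik, A. Oblomkov, A. Okounkov and R. Pandharipande, \emph{Gromov--Witten/Donaldson--Thomas correspondence for toric 3-folds}, Invent. Math. 186 (2011).
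\bibitem[MPS]{MPS} R. Mukherjee, A. Paul and R. K. Singh, \emph{Enumeration of rational curves in a moving family of $\PP^2$}, arXiv:1808.04237.
\bibitem[NO]{NO} N. Nekrasov and A. Okounkov, \emph{Seiberg--Witten theory and random partitions}, in: The unity of mathematics, Birkh\"auser, 2006.
\bibitem[NY]{NY} H. Nakajima and K. Yoshioka, \emph{Instanton counting on blowup I}, Invent. Math. 162 (2005).
\bibitem[OP]{OP} A. Okounkov and R. Pandharipande, \emph{Quantum cohomology of the Hilbert scheme of points in the plane}, Invent. Math. 179 (2010).
\bibitem[Pa]{Pa} J. Pardon, \emph{Universally counting curves in Calabi--Yau threefolds}, arXiv:2308.02948, version of August 2025.
\bibitem[PP]{PP} R. Pandharipande and A. Pixton, \emph{Gromov--Witten/Pairs descendent correspondence for toric 3-folds}, Geom. Topol. 18 (2014); arXiv:1203.0468.
\bibitem[PT1]{PT1} R. Pandharipande and R. P. Thomas, \emph{The 3-fold vertex via stable pairs}, Geom. Topol. 13 (2009).
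\bibitem[PT2]{PT2} R. Pandharipande and R. P. Thomas, \emph{Stable pairs and BPS invariants}, J. Amer. Math. Soc. 23 (2010).
\bibitem[Sch]{Sch} I. Schur, \emph{\"Uber die Darstellung der symmetrischen und der alternierenden Gruppe durch gebrochene lineare Substitutionen}, J. Reine Angew. Math. 139 (1911).
\bibitem[Ta]{Ta} C. H. Taubes, \emph{Seiberg--Witten and Gromov invariants for symplectic 4-manifolds}, International Press, 2000.
\bibitem[Tz]{Tz} Y.-J. Tzeng, \emph{A proof of the G\"ottsche--Yau--Zaslow formula}, J. Differential Geom. 90 (2012).
\end{thebibliography}

\end{document}
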